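\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\vnt}{\mathbin{\overline{\otimes}}}

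\begin{document}

\title[Approximation properties of $L^p$-spaces]{Approximation properties of noncommutative $L^p$-spaces for arbitrary von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a von Neumann algebra $M$ has the weak$^*$ operator approximation property, then $L^p(M)$ has the completely contractive approximation property for all $1<p<\infty$. Likewise, Grothendieck's approximation property passes from $M_*$ to $L^p(M)$, and in fact both properties propagate from any exponent to all exponents closer to $2$. We also prove that the operator space and the completely contractive approximation properties are equivalent for every reflexive noncommutative $L^p$-space, which removes the QWEP assumption from a theorem of Junge and Ruan. The proofs take place in finite corners of the continuous core. The results are applied to Fourier multipliers on discrete groups.
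\end{abstract}

\keywords{approximation property, noncommutative $L^p$-space, continuous core, QWEP}
\maketitle

\section{Introduction}

The study of finite rank approximation goes back to the memoir \cite{Gro}, in which Grothendieck introduced the approximation property (AP) and found that for reflexive Banach spaces it automatically upgrades to the metric approximation property (MAP). All classical $L^p$-spaces have the MAP. Their noncommutative counterparts behave differently: Szankowski's work \cite{Sza} yields noncommutative $L^p$-spaces without the AP for $p>80$, and Huang and Xu \cite{HX} have recently exhibited such spaces for all $1<p<\infty$, $p\neq2$. In operator space theory one studies instead the operator space, completely bounded and completely contractive approximation properties (OAP, CBAP and CCAP), as well as their weak$^*$ versions for von Neumann algebras. For the von Neumann algebra $L(\Gamma)$ of a discrete group, the w$^*$CBAP is weak amenability of $\Gamma$, and the w$^*$OAP is the approximation property of Haagerup and Kraus \cite{HK}. Lafforgue and de la Salle \cite{LdlS}, and then de Laat and de la Salle \cite{dLdlS}, showed that $L^p(L(\Gamma))$ fails the OAP for suitable higher rank lattices and suitable $p$. The exact range of such exponents is a subject of current research, see \cite{dlS} and \cite{SL3}.

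The main positive results are due to Junge and Ruan \cite{JR}. For $1<p<\infty$ they proved that $L^p(L(\Gamma))$ has the OAP if $\Gamma$ has the approximation property, and the CBAP if $\Gamma$ is weakly amenable. Building on work of Junge (see also \cite{Jun}), they further showed that the OAP and the CCAP of $L^p(M)$ are equivalent when $M$ has the quotient weak expectation property (QWEP). Each of these results carries a restriction. The first two rely on Herz--Schur multipliers, which act on all the spaces $L^p(L(\Gamma))$ at once, whereas a finite rank map on a general von Neumann algebra need not act on any $L^p$-space. The third needs the QWEP, which is not automatic by \cite{MIP}, and Junge and Ruan point out that they have no general operator space version of Grothendieck's theorem. An unconditional statement of this kind was obtained in \cite[Section 3]{LdlS} for Schur multipliers on Schatten classes, but it does not produce finite rank maps on $L^p(L(\Gamma))$.

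This leaves two basic questions, which to our knowledge have remained open. Do the approximation properties of a von Neumann algebra pass to its $L^p$-spaces? Does the analogue of Grothendieck's theorem hold for all noncommutative $L^p$-spaces? We answer both affirmatively. The definitions are recalled in Section \ref{Sec=Prelim}.

\begin{introtheorem}\label{Thm=A}
Let $M$ be a von Neumann algebra and let $1<p<\infty$. If $M$ has the w$^*$OAP, in particular if it has the w$^*$CBAP with any constant, then $L^p(M)$ has the CCAP. If the Banach space $M_*$ has the AP, then $L^p(M)$ has the MAP.
\end{introtheorem}

Our strategy is borrowed from the work of Caspers, Klisse, Skalski, Vos and Wasilewski on the relative Haagerup property \cite{CKSVW}, which in turn builds on \cite{CS}. There the approximating maps are moved to finite corners of the continuous core, improved with the help of the trace, and moved back, with Takesaki duality making the round trip possible. We show that the same route is open for $L^p$-spaces. (Haagerup's reduction method \cite{HJX} is a close relative of it.) Inside the corners different arguments are needed. We do not try to extend given maps to $L^p$. We work on the dual side, where a trace class operator on $L^2$ can be cut down by a spectral projection so as to become nuclear on $L^p$. Contractivity is then obtained by an ultraproduct argument in the spirit of \cite{Jun} and \cite{JR}, in which an elementary lemma on the Mazur map takes the place of the QWEP. The method gives the following more general statement.

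\begin{introtheorem}\label{Thm=B}
Let $M$ be a von Neumann algebra and let $1\leq p<\infty$ and $1<q<\infty$ satisfy $|\frac1q-\frac12|\leq|\frac1p-\frac12|$. If $L^p(M)$ has the OAP (resp.\ the AP), then $L^q(M)$ has the CCAP (resp.\ the MAP). In particular, for $1<p<\infty$ the OAP, the CBAP and the CCAP of $L^p(M)$ are equivalent.
\end{introtheorem}

For groups the approximating maps can be taken to be multipliers. The next result was proved in \cite{JR} under the additional assumption that $L(\Gamma)$ has the QWEP.

\begin{introcorollary}\label{Cor=C}
Let $\Gamma$ be a discrete group with the approximation property of Haagerup and Kraus and let $1<p<\infty$. Then there is a net of finitely supported functions on $\Gamma$, converging to $1$ pointwise, whose Fourier multipliers are completely contractive on $L^p(L(\Gamma))$.
\end{introcorollary}

The paper is arranged as follows. Section \ref{Sec=Prelim} collects the facts we quote and rephrases the approximation properties by trace duality. Section \ref{Sec=Finite} treats finite von Neumann algebras and contains most of the work. In Section \ref{Sec=Core} we use crossed products to reduce the general case to the finite one. Theorems \ref{Thm=A} and \ref{Thm=B} are deduced in Section \ref{Sec=Main}. In Section \ref{Sec=Examples} we prove Corollary \ref{Cor=C} and discuss examples which show the limits of the results.

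\section{Preliminaries and notation}\label{Sec=Prelim}

\subsection{General notation}
We write $p'$ for the exponent conjugate to $p$ and $\odot$ for the algebraic tensor product. The $m\times m$ matrices are denoted by $\Mat_m$; they carry the non-normalised trace $\Tr$ and the associated Schatten norms $\|\cdot\|_p$.

\subsection{Noncommutative $L^p$-spaces}
We refer to \cite{PX} for the Haagerup spaces $L^p(M)$, with $L^\infty(M)=M$. For $1<p\leq\infty$ the space $L^p(M)$ is the dual of $L^{p'}(M)$ under the pairing $\langle x,y\rangle=\tr(xy)$, and adjoints $T^*$ are taken with respect to this pairing. The density of $\omega\in M_*^+$ is $D_\omega\in L^1(M)$. If $M$ has a faithful normal tracial state $\tau$ we use the tracial spaces $L^p(M,\tau)$, which decrease with $p$ and form a complex interpolation scale. We need the following facts.

\begin{itemize}
\item[(F1)] For the natural operator space structure, a map $T:L^p(M)\to L^p(N)$ satisfies
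\[
\|T\|_{\cb}=\sup_m\|\id\otimes T:L^p(\Mat_m\otimes M)\to L^p(\Mat_m\otimes N)\|,
\]
see \cite[Lemma 1.7]{Pis98}. Hence $\|T^*\|_{\cb}=\|T\|_{\cb}$, and $\|T\|_{\cb}=\|T\|$ if $p=2$ or if $T$ has rank one.
\item[(F2)] For $1<p<\infty$ the space $L^p(M)$ is uniformly smooth, with a bound on the modulus depending only on $p$ \cite[Section 5]{PX}. For $1\leq p,q<\infty$ the Mazur map $L^p(M)\to L^q(M)$, $v|z|\mapsto v|z|^{p/q}$, is uniformly continuous on bounded sets, with a modulus independent of $M$ \cite{Ray}, \cite{Ric}.
\item[(F3)] If $H$ is a Hilbert space, $R:M\to H$ is bounded and $(x_k)$ is a finite family in $M$, then
\[
\sum_k\|Rx_k\|^2\leq\|R\|^2\Big(\Big\|\sum_kx_k^*x_k\Big\|+\Big\|\sum_kx_kx_k^*\Big\|\Big).
\]
This is the little Grothendieck inequality of Pisier, with Haagerup's constant \cite[Appendix]{Haa}.
\item[(F4)] Let $\Phi:M\to N$ be normal, unital and completely positive, and let $\chi$ be a faithful normal state on $N$ such that $\psi=\chi\circ\Phi$ is faithful. For $1\leq r<\infty$ the map
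\[
D_\psi^{1/2r}xD_\psi^{1/2r}\mapsto D_\chi^{1/2r}\Phi(x)D_\chi^{1/2r},\qquad x\in M,
\]
is densely defined and extends to a complete contraction $L^r(M)\to L^r(N)$. This is \cite[Theorem 5.1]{HJX} applied to the maps $\id\otimes\Phi$.
\end{itemize}

\subsection{Approximation properties and trace duality}
A Banach space has the \emph{AP} if its identity is a limit of finite rank maps uniformly on compact sets, and the \emph{MAP} if these maps can be chosen contractive. A reflexive space with the AP has the MAP \cite[Section VIII.4]{DU}. An operator space $E$ has the \emph{OAP} if there are finite rank maps $T_i$ with $\id\otimes T_i\to\id$ pointwise on $\mathcal K(\ell^2)\otimes_{\min}E$. It has the \emph{CBAP} (resp.\ \emph{CCAP}) if there are finite rank maps $T_i\to\id$ pointwise with $\sup_i\|T_i\|_{\cb}$ finite (resp.\ at most $1$). The CBAP implies the OAP.

A von Neumann algebra $M$ has the \emph{w$^*$OAP} if there are normal finite rank maps $T_i$ with $\id\otimes T_i\to\id$ point-$\sigma$-weakly on $\cB(\ell^2)\vnt M$. It has the \emph{w$^*$CBAP} if there are such maps converging to the identity point-$\sigma$-weakly on $M$ with $\sup_i\|T_i\|_{\cb}<\infty$. Either property implies that $M_*$, equivalently $L^1(M)$, has the OAP; see \cite[Section 2]{HK} and \cite[Section 11.2]{ER}.

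We treat the \emph{Banach setting} and the \emph{operator space setting} simultaneously. For $1<p\leq\infty$ let $\cB_p=\cB_p(M)$ be the space of all bounded maps on $L^p(M)$ in the first setting and of all completely bounded maps in the second, with the corresponding norm. Let $\cN_p=\cN_p(M)$ be the closure of $L^p(M)\odot L^{p'}(M)$ in $\cB_p^*$, where
\[
\langle T,x\otimes y\rangle=\tr(T(x)y).
\]
Thus $\cN_p$ is the Banach space, resp.\ operator space, projective tensor product of $L^p(M)$ with its predual, and $\cN_p^*=\cB_p$. Let $\cF_p=\cF_p(M)\subseteq\cB_p$ be the span of the maps $x\mapsto\tr(xb)a$ with $a\in L^p(M)$ and $b\in L^{p'}(M)$.

\begin{dfn}
We say that $M$ has \emph{property $(A_p)$} if $\langle\id,u\rangle=0$ for every $u\in\cN_p$ which annihilates $\cF_p$. Equivalently, $\id$ lies in the weak$^*$ closure of $\cF_p$.
\end{dfn}

By the trace criteria of Grothendieck \cite[Theorem 1.e.4]{LT} and of Effros and Ruan \cite[Section 11.2]{ER}, for $1\leq r<\infty$ we have
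\begin{equation}\label{Eqn=Criterion}
L^r(M)\text{ has the AP (resp.\ the OAP)}\iff M\text{ has }(A_{r'})
\end{equation}
in the respective setting. Taking adjoints shows that $(A_p)$ and $(A_{p'})$ are equivalent for $1<p<\infty$. Property $(A_2)$ always holds.

\begin{lem}\label{Lem=Permanence}
Let $1\leq r<\infty$ and let $\cC$ be a class of von Neumann algebras. Let $(R_i)$ be a net of maps on $L^r(M)$ with $\sup_i\|R_i\|_{\cb}<\infty$ and $R_i\to\id$ pointwise weakly.
\begin{enumerate}
\item Suppose that each $R_i$ is a finite sum of maps $BA$, where $A:L^r(M)\to L^r(N)$ and $B:L^r(N)\to L^r(M)$ are completely bounded and $N\in\cC$. If $L^r(N)$ has the AP (resp.\ the OAP) for all $N\in\cC$, then so does $L^r(M)$.
\item Suppose that each $R_i$ is a single such product, with $A$ and $B$ completely contractive. If $L^r(N)$ has the CCAP for all $N\in\cC$, then so does $L^r(M)$.
\end{enumerate}
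\end{lem}

\begin{proof}
(1) Let $u\in\cN_{r'}(M)$ annihilate $\cF_{r'}(M)$. The element $v=(B^*\otimes A)u\in\cN_{r'}(N)$ satisfies $\langle T,v\rangle=\langle A^*TB^*,u\rangle$, so it annihilates $\cF_{r'}(N)$. By \eqref{Eqn=Criterion} we get $\langle(BA)^*,u\rangle=\langle\id,v\rangle=0$, and hence $\langle R_i^*,u\rangle=0$. The bounded net $(R_i^*)$ converges to $\id$ on elementary tensors, so also on $\cN_{r'}(M)$. Thus $\langle\id,u\rangle=0$.

(2) Each $R_i$, and therefore the identity, lies in the point-weak closure of the set of finite rank complete contractions. This set is convex, so its point-weak and point-norm closures agree.
\end{proof}

\section{Approximation properties in the finite case}\label{Sec=Finite}

Throughout this section $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$.

\subsection{Dependence on the exponent}
The following proposition holds in both settings.

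\begin{prop}\label{Prop=Monotone}
Let $2<q<p\leq\infty$. If $M$ has $(A_p)$, then it has $(A_q)$.
\end{prop}

\begin{proof}
Let $u\in\cN_q$ annihilate $\cF_q$. We have to show that $\langle\id,u\rangle=0$.

\emph{Step 1: splitting $u$.} Let $\cB$ be the space of all pairs $(T,S)\in\cB_p\oplus_\infty\cB_2$ such that $\tau(T(x)y)=\tau(S(x)y)$ for all $x,y\in M$. It is a weak$^*$ closed subspace of $(\cN_p\oplus_1\cN_2)^*$. If $(T,S)\in\cB$ then $S$ extends $T$. By interpolation, applied at each matrix level in the operator space setting, $S$ restricts to a map $S_q\in\cB_q$ of norm at most $\|(T,S)\|$.

Hence each $v\in\cN_q$ defines a functional $(T,S)\mapsto\langle S_q,v\rangle$ on $\cB$ of norm at most $\|v\|$. For $v\in M\odot M$ this functional equals $\langle T,v\rangle$ and is weak$^*$ continuous. Now $M\odot M$ is dense in $\cN_q$, and the weak$^*$ continuous functionals on $\cB$ form a norm closed subspace of $\cB^*$, namely a quotient of $\cN_p\oplus_1\cN_2$. So there are $u_0\in\cN_p$ and $u_1\in\cN_2$ with
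\begin{equation}\label{Eqn=Split}
\langle S_q,u\rangle=\langle T,u_0\rangle+\langle S,u_1\rangle,\qquad(T,S)\in\cB.
\end{equation}

\emph{Step 2: cutting down $u_1$.} By (F1), in both settings $\cN_2$ is the Banach space projective tensor product of $L^2(M)$ with itself. We may therefore write $u_1=\sum_k\xi_k\otimes\eta_k$ with $\sum_k(\|\xi_k\|_2^2+\|\eta_k\|_2^2)<\infty$. Put
\[
h=\sum_k(\xi_k^*\xi_k+\xi_k\xi_k^*)\in L^1(M)^+,\qquad e_n=\chi_{[0,n]}(h),\qquad C_n(x)=e_nxe_n.
\]
The maps $C_n$ are completely contractive on every $L^r(M)$. Fix $n$ and set $x_k=C_n(\xi_k)$. Then
\[
\sum_k(x_k^*x_k+x_kx_k^*)\leq e_nhe_n\leq n,
\]
and in particular $x_k\in M$. Any $T\in\cB_p$ restricts to a map $M\to L^2(M)$ of norm at most $\|T\|$. So by (F3) and the Cauchy--Schwarz inequality, for every finite set $I$ of indices,
\[
\Big|\Big\langle T,\sum_{k\in I}x_k\otimes\eta_k\Big\rangle\Big|\leq\sqrt{2n}\,\|T\|\Big(\sum_{k\in I}\|\eta_k\|_2^2\Big)^{1/2}.
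\]
Here $\eta_k\in L^2(M)\subseteq L^{p'}(M)$. It follows that $\sum_kx_k\otimes\eta_k$ converges in $\cN_p$. Define
\[
w_n=(C_n\otimes\id)u_0+\sum_kx_k\otimes\eta_k\in\cN_p.
\]
Applying \eqref{Eqn=Split} to $(TC_n,SC_n)$ gives
\begin{equation}\label{Eqn=Cut}
\langle T,w_n\rangle=\langle S_qC_n,u\rangle,\qquad(T,S)\in\cB.
\end{equation}

\emph{Step 3: conclusion.} Let $a,b\in M$ and let $T$ and $S$ be given by $x\mapsto\tau(xb)a$. Then $S_qC_n\in\cF_q$, so $\langle T,w_n\rangle=0$ by \eqref{Eqn=Cut}. These maps $T$ span a norm dense subspace of $\cF_p$, so $w_n$ annihilates $\cF_p$. Property $(A_p)$ and \eqref{Eqn=Cut} now yield
\[
\langle C_n,u\rangle=\langle\id,w_n\rangle=0.
\]
Since $e_n\uparrow1$, the complete contractions $C_n$ converge to the identity pointwise on $L^q(M)$. Hence $\langle\id,u\rangle=0$.
\end{proof}

\subsection{Contractivity of the approximating maps}
In this subsection we work in the operator space setting and $1<p<\infty$. For $z\in L^p(\Mat_m\otimes M)$ with polar decomposition $z=v|z|$ put $J_p(z)=|z|^{p-1}v^*$, so that
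\begin{equation}\label{Eqn=Duality}
\langle z,J_p(z)\rangle=\|z\|_p^p,\qquad\|J_p(z)\|_{p'}=\|z\|_p^{p-1}.
\end{equation}
The point of the next lemma is that the subspace $W$ does not depend on $m$.

\begin{lem}\label{Lem=Mazur}
Let $x_1,\dots,x_k\in M$ be contractions and let $\varepsilon>0$. There is a finite-dimensional subspace $W\subseteq M$ such that for all $m$ and all $a_1,\dots,a_k\in\Mat_m$ with $\|a_i\|_p\leq1$, the element $J_p(\sum_ia_i\otimes x_i)$ is within distance $\varepsilon$ of $\Mat_m\otimes W$ in $L^{p'}(\Mat_m\otimes M)$.
\end{lem}

\begin{proof}
Put $z=\sum_ia_i\otimes x_i$ and
\[
d=\Big(\sum_i(a_i^*a_i+a_ia_i^*)\Big)^{1/2},\qquad e_j=\chi_{[2^j,2^{j+1})}(d),\quad j\in\Z.
\]
As $d$ is the modulus of a column with entries $a_i$ and $a_i^*$, we have $\|d\|_p\leq2k$. We first make $z$ block diagonal, with $d$ essentially constant on each block, and then use polynomial approximation in the blocks.

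\emph{Step 1: block diagonal approximation.} Let $a$ be one of the $a_i$. Since $a^*a\leq d^2$ and $aa^*\leq d^2$, we have $a=\sum_{j,l}e_lae_j$, and $e_lae_j$ has operator norm at most $2^{\min(j,l)+1}$. Its rank is at most $\Tr(e_{\max(j,l)})$. Therefore, for $s\in\Z$,
\begin{equation}\label{Eqn=Decay}
\sum_j\|e_{j+s}ae_j\|_p^p\leq2^{p(1-|s|)}\sum_l2^{pl}\Tr(e_l)\leq2^{p(1-|s|)}(2k)^p.
\end{equation}
For an integer $L\geq1$ and $t\in\{0,\dots,L-1\}$ partition $\Z$ into the intervals $I_b=[t+bL,t+(b+1)L)$, $b\in\Z$. Set $P_b=\sum_{j\in I_b}e_j$ and $\Phi_t(a)=\sum_bP_baP_b$. Let $\Delta(s,t)$ be the set of those $j$ for which $j$ and $j+s$ lie in different intervals. Then
\[
a-\Phi_t(a)=\sum_sa_{s,t},\qquad\text{where}\qquad a_{s,t}=\sum_{j\in\Delta(s,t)}e_{j+s}ae_j.
\]
The summands of $a_{s,t}$ have mutually orthogonal left supports and mutually orthogonal right supports, so the $p$-th powers of their norms add up. A given $j$ belongs to $\Delta(s,t)$ for at most $|s|$ values of $t$. By \eqref{Eqn=Decay} and Jensen's inequality,
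\[
\frac1L\sum_t\|a_{s,t}\|_p\leq\Big(\frac{|s|}L\Big)^{1/p}2^{1-|s|}\,2k.
\]
We sum over $s$ and $i$, using $\sum_s|s|2^{1-|s|}=8$, and find a value of $t$ for which $z'=\sum_i\Phi_t(a_i)\otimes x_i$ satisfies
\[
\|z-z'\|_p\leq16k^2L^{-1/p}.
\]
Both $z$ and $z'$ have norm at most $k$. By (F2) we can thus fix $L$, depending only on $k$, $p$ and $\varepsilon$, such that $\|J_p(z)-J_p(z')\|_{p'}\leq\varepsilon/2$.

\emph{Step 2: polynomial approximation.} With $\lambda_b=2^{t+(b+1)L}$ we have $2^{-L}\lambda_bP_b\leq dP_b\leq\lambda_bP_b$. Hence
\[
y_b=(k\lambda_b)^{-1}\sum_iP_ba_iP_b\otimes x_i
\]
is a contraction in $P_b\Mat_mP_b\otimes M$, and $J_p(z')=\sum_b(k\lambda_b)^{p-1}J_p(y_b)$. Given $\delta>0$, the Weierstrass theorem provides a polynomial $g$ with $|g(s^2)s-s^{p-1}|\leq\delta$ on $[0,1]$. Then $J_p(y_b)-g(y_b^*y_b)y_b^*$ lies in $P_b\Mat_mP_b\otimes M$ and has operator norm at most $\delta$. The element
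\[
w=\sum_b(k\lambda_b)^{p-1}g(y_b^*y_b)y_b^*
\]
belongs to $\Mat_m\otimes W$, where $W$ is the span of the words of length at most $2\deg g+1$ in the $x_i$ and $x_i^*$. As $(p-1)p'=p$,
\[
\|J_p(z')-w\|_{p'}^{p'}\leq\delta^{p'}\sum_b(k\lambda_b)^p\Tr(P_b)\leq\delta^{p'}(2^Lk)^p\|d\|_p^p\leq\delta^{p'}(2^{L+1}k^2)^p.
\]
This is at most $(\varepsilon/2)^{p'}$ for some $\delta$ depending only on $k$, $p$ and $\varepsilon$. So $W$ is independent of $m$ and of the $a_i$.
\end{proof}

We can now show that completely integral maps on $L^p(M)$ are completely nuclear. The use of the duality map to obtain a contractive projection in the proof is classical, see \cite{Cal}.

\begin{prop}\label{Prop=Integral}
Every linear functional $F$ of norm at most $1$ on $(\cF_p,\|\cdot\|_{\cb})$ is the restriction of an element $u\in\cN_p$ with $\|u\|\leq1$.
\end{prop}

\begin{proof}
Write $X_m=L^p(\Mat_m\otimes M)$ and $X_m'=L^{p'}(\Mat_m\otimes M)$. Consider the functionals $T\mapsto\langle(\id\otimes T)x,y\rangle$ on $\cF_p$, where $m$ is arbitrary and $x$ and $y$ lie in the unit balls of $X_m$ and $X'_m$. They form a balanced set, which is norming by (F1). It is also convex, as one sees from the direct sums $\theta^{1/p}x_1\oplus(1-\theta)^{1/p}x_2$ and $\theta^{1/p'}y_1\oplus(1-\theta)^{1/p'}y_2$. By the bipolar theorem it is weak$^*$ dense in the unit ball of $\cF_p^*$.

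Consequently there are an ultrafilter $\cU$, Banach space ultraproducts $Z=(X_{m_\iota})_\cU$ and $Z'=(X'_{m_\iota})_\cU$, and vectors $x\in Z$, $y\in Z'$ of norm at most $1$ such that
\[
F(T)=\langle\widetilde Tx,y\rangle,\qquad T\in\cF_p.
\]
Here $Z$ and $Z'$ are paired by the limit along $\cU$, and for $T\in\cB_p$ we write $\widetilde T$ and $\widetilde T^*$ for the maps induced by $\id\otimes T$ on $Z$ and by $\id\otimes T^*$ on $Z'$.

Let $Z_0\subseteq Z$ be the closed span of the vectors $(a_\iota\otimes c)_\cU$ with $c\in M$ and $\sup_\iota\|a_\iota\|_p<\infty$. Define $Z_0'\subseteq Z'$ in the same way, with $p'$ in place of $p$. For $b\in L^{p'}(M)$ the slice map $\id\otimes\tau(\,\cdot\,b):X_m\to(\Mat_m,\|\cdot\|_p)$ has norm at most $\|b\|_{p'}$, and symmetrically for $X_m'$. Since $M$ is dense in $L^p(M)$ and in $L^{p'}(M)$, it follows that
\begin{equation}\label{Eqn=Ranges}
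\widetilde T(Z)\subseteq Z_0,\qquad\widetilde T^*(Z')\subseteq Z_0',\qquad T\in\cF_p.
\end{equation}

By (F2) the maps $J_p$ and $J_{p'}$ induce continuous maps $Z\to Z'$ and $Z'\to Z$, which still satisfy \eqref{Eqn=Duality}. If $W\subseteq M$ is finite-dimensional, any bounded family $w_\iota\in\Mat_{m_\iota}\otimes W$ in $X'_{m_\iota}$ defines an element of $Z_0'$, because its coefficients with respect to a basis of $W$ are slices. So Lemma \ref{Lem=Mazur}, together with homogeneity and continuity, gives $J_p(Z_0)\subseteq Z_0'$. Applied with $p'$ it gives $J_{p'}(Z_0')\subseteq Z_0$.

\medskip
\noindent\emph{Claim.} There is $x_0\in Z_0$ with $\|x_0\|\leq1$ and $\langle x_0,w\rangle=\langle x,w\rangle$ for all $w\in Z_0'$.

\smallskip
\noindent\emph{Proof of the claim.} Let $\kappa\leq1$ be the norm of $\langle x,\cdot\rangle$ on $Z_0'$; we may assume $\kappa>0$. By (F2) the space $Z_0'$ is uniformly smooth, hence reflexive, so $\langle x,w_0\rangle=\kappa$ for some unit vector $w_0\in Z_0'$. Both $\kappa^{-1}x$ and $J_{p'}(w_0)$ define functionals of norm one on $Z_0'$ which take the value $1$ at $w_0$. By smoothness they agree on $Z_0'$, and we take $x_0=\kappa J_{p'}(w_0)$.

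\medskip
By symmetry there is $y_0\in Z_0'$ with $\|y_0\|\leq1$ which agrees with $y$ on $Z_0$. For $T\in\cF_p$ we obtain from \eqref{Eqn=Ranges} that
\[
F(T)=\langle x,\widetilde T^*y\rangle=\langle x_0,\widetilde T^*y\rangle=\langle\widetilde Tx_0,y\rangle=\langle\widetilde Tx_0,y_0\rangle.
\]
The last expression defines a functional $u$ on all of $\cB_p$. It is bilinear in $(x_0,y_0)$ and has norm at most $\|x_0\|\|y_0\|$. For generators $(a_\iota\otimes c)_\cU\in Z_0$ and $(a'_\iota\otimes c')_\cU\in Z_0'$ the corresponding functional is $\lim_\cU\Tr(a_\iota a'_\iota)\,c\otimes c'$. As $\cN_p$ is norm closed in $\cB_p^*$, we conclude that $u\in\cN_p$.
\end{proof}

\begin{cor}\label{Cor=Contractive}
Let $V\subseteq\cF_p$ be a linear subspace whose weak$^*$ closure in $\cB_p$ contains the identity. Then the identity is a point-norm limit of complete contractions from $V$. In particular, if $M$ has $(A_p)$ then $L^p(M)$ has the CCAP.
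\end{cor}

\begin{proof}
Let $v\in\cN_p$ have modulus at most $1$ on the unit ball of $V$. By the Hahn--Banach theorem and Proposition \ref{Prop=Integral} there is $u\in\cN_p$ with $\|u\|\leq1$ which agrees with $v$ on $V$, and hence on the weak$^*$ closure of $V$. Thus $|\langle\id,v\rangle|=|\langle\id,u\rangle|\leq1$. By the bipolar theorem $\id$ lies in the weak$^*$ closure of the unit ball of $V$. It therefore lies in the point-weak closure of this ball, which by convexity is the point-norm closure.
\end{proof}

\section{For arbitrary $M$: reduction to finite corners of the core}\label{Sec=Core}

\subsection{Corners and matrix amplifications}
For a von Neumann algebra $M$ and a class $\cC$ of von Neumann algebras we write $M\prec\cC$ if the following holds for every $1\leq r<\infty$: there are $N_i\in\cC$ and complete contractions
\[
A_i:L^r(M)\to L^r(N_i),\qquad B_i:L^r(N_i)\to L^r(M)
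\]
with $B_iA_i\to\id$ pointwise weakly. By Lemma \ref{Lem=Permanence} the AP, the OAP and the CCAP of $L^r$ then pass from the members of $\cC$ to $M$.

\begin{lem}\label{Lem=Corners}
Let $M$ be a von Neumann algebra and let $1\leq r<\infty$.
\begin{enumerate}
\item If $e\in M$ is a projection, then $eMe\prec\{M\}$.
\item If $(e_i)$ is a net of projections increasing to $1$, then $M\prec\{e_iMe_i\}_i$.
\item If $L^r(M)$ has the AP (resp.\ the OAP), then so does $L^r(M\vnt\cB(H))$ for every Hilbert space $H$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $L^r(eMe)=eL^r(M)e$, the inclusion and the compression are completely contractive, and $e_iye_i\to y$ for $y\in L^r(M)$. This gives (1) and (2). The identity of $L^r(\Mat_m\otimes M)$ is the sum of the $m^2$ projections onto the matrix entries, each of which factors through $L^r(M)$ by complete contractions. So Lemma \ref{Lem=Permanence}(1) proves (3) for finite-dimensional $H$, and the general case follows from (2).
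\end{proof}

\subsection{Passing to crossed products}
Let $M$ be $\sigma$-finite, in standard form on $H$, and let $\alpha$ be an action of $\R$ on $M$, implemented by the unitary group $(U_s)$. The crossed product $M\rtimes_\alpha\R\subseteq M\vnt\cB(L^2(\R))$ is generated by the operators
\[
(\pi(x)\xi)(t)=\alpha_{-t}(x)\xi(t),\qquad(\lambda_s\xi)(t)=\xi(t-s),
\]
where $x\in M$, $s\in\R$ and $\xi\in L^2(\R,H)$. The maps $T_j$ below are those of \cite[Section 4]{CKSVW}, written as slice maps.

\begin{prop}\label{Prop=Crossed}
The algebra $M\rtimes_\alpha\R$ is $\sigma$-finite and $M\prec\{M\rtimes_\alpha\R\}$.
\end{prop}

\begin{proof}
Put $N=M\rtimes_\alpha\R$. Let $\omega_j$ be the vector state on $\cB(L^2(\R))$ of the Gaussian $f_j(t)=(j/\pi)^{1/4}e^{-jt^2/2}$, and let $T_j:N\to M$ be the restriction of $\id\otimes\omega_j$. This map is normal, unital and completely positive, and
\[
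\Theta_j(x):=T_j(\pi(x))=\int_\R f_j(t)^2\alpha_{-t}(x)\,dt,\qquad x\in M.
\]
It is also faithful. Indeed, if $T_j(y^*y)=0$ then $y$ vanishes on $H\otimes f_j$. The algebra $N$ commutes with the unitaries $\xi\mapsto U_s\xi(\,\cdot+s)$, so $y$ vanishes on $H\otimes f_j(\,\cdot+s)$ for all $s$. The translates of $f_j$ span a dense subspace of $L^2(\R)$, whence $y=0$.

Fix a faithful normal state $\psi$ on $M$. Then $\psi\circ T_j$ is a faithful normal state on $N$, and $\psi_j=\psi\circ\Theta_j$ is one on $M$. Write $D=D_\psi$ and $D_j=D_{\psi_j}$. Applying (F4) to $\pi$ and to $T_j$ we get complete contractions $A_j:L^r(M)\to L^r(N)$ and $B_j:L^r(N)\to L^r(M)$ with
\[
B_jA_j\big(D_j^{1/2r}xD_j^{1/2r}\big)=D^{1/2r}\Theta_j(x)D^{1/2r},\qquad x\in M.
\]
The map $t\mapsto\psi\circ\alpha_t$ is norm continuous, so $\|D_j-D\|_1=\|\psi_j-\psi\|\to0$. By (F2), $D_j^{1/2r}\to D^{1/2r}$ in $L^{2r}(M)$, and H\"older's inequality gives
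\[
\big\|B_jA_j\big(D^{1/2r}xD^{1/2r}\big)-D^{1/2r}\Theta_j(x)D^{1/2r}\big\|_r\to0.
\]
Finally $\Theta_j(x)\to x$ $\sigma$-weakly, so $D^{1/2r}\Theta_j(x)D^{1/2r}\to D^{1/2r}xD^{1/2r}$ weakly in $L^r(M)$. Since $D^{1/2r}MD^{1/2r}$ is dense, $B_jA_j\to\id$ pointwise weakly.
\end{proof}

\subsection{Passing to the core and back}
Let $\varphi$ be a faithful normal state on $M$ and let $N=M\rtimes_{\sigma^\varphi}\R$ be the continuous core. It carries a faithful normal semifinite trace and the dual action $\theta$, and Takesaki duality \cite[Theorem X.2.3]{Tak} states that
\begin{equation}\label{Eqn=Takesaki}
N\rtimes_\theta\R\cong M\vnt\cB(L^2(\R)).
\end{equation}
Choose non-zero projections $p_k\in N$ of finite trace increasing to $1$, for example the spectral projections used in \cite[Section 4.3]{CKSVW}. Each corner $N_k=p_kNp_k$ has a faithful normal tracial state.

\begin{thm}\label{Thm=Core}
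Let $1\leq r<\infty$. The following are equivalent:
\begin{enumerate}
\item $L^r(M)$ has the AP (resp.\ the OAP);
\item $L^r(N)$ has the AP (resp.\ the OAP);
\item $L^r(N_k)$ has the AP (resp.\ the OAP) for every $k$.
\end{enumerate}
Moreover, if every $L^r(N_k)$ has the CCAP, then so does $L^r(M)$.
\end{thm}

\begin{proof}
Assume (1). By Lemma \ref{Lem=Corners}(3) and \eqref{Eqn=Takesaki} the property holds for $L^r(N\rtimes_\theta\R)$. Proposition \ref{Prop=Crossed} shows that $N$ is $\sigma$-finite and, applied to $\theta$, that $N\prec\{N\rtimes_\theta\R\}$. This gives (2). Lemma \ref{Lem=Corners}(1) shows that (2) implies (3). The remaining statements follow from $N\prec\{N_k\}_k$ and $M\prec\{N\}$.
\end{proof}

\section{Main results}\label{Sec=Main}

It remains to combine the two preceding sections.

\begin{proof}[Proof of Theorem \ref{Thm=B}]
As $L^q(M)$ is reflexive, in the Banach setting it suffices to prove that it has the AP.

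Suppose first that $M$ has a faithful normal tracial state. Put $\bar p=\max(p,p')$ and $\bar q=\max(q,q')$, so that $2\leq\bar q\leq\bar p\leq\infty$ and $\bar q<\infty$. By \eqref{Eqn=Criterion} and the remark following it, $M$ has $(A_{\bar p})$. Then $M$ has $(A_{\bar q})$: this is trivial if $\bar q\in\{2,\bar p\}$, and is Proposition \ref{Prop=Monotone} otherwise. Hence $M$ has $(A_q)$ and $(A_{q'})$. In the Banach setting $L^q(M)$ therefore has the AP, and in the operator space setting it has the CCAP by Corollary \ref{Cor=Contractive}.

Next let $M$ be $\sigma$-finite. By Theorem \ref{Thm=Core} with $r=p$ the hypothesis passes to the corners $N_k$. The conclusion holds for these by the previous paragraph, and it passes back to $M$ by Theorem \ref{Thm=Core} with $r=q$.

For general $M$ the $\sigma$-finite projections form a net $(e_i)$ increasing to $1$. By Lemma \ref{Lem=Corners} the hypothesis passes to each $e_iMe_i$ and the conclusion passes back to $M$. The last assertion of the theorem is the case $q=p$.
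\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=A}]
If $M$ has the w$^*$OAP or the w$^*$CBAP, then $L^1(M)$ has the OAP. As a Banach space $L^1(M)$ is $M_*$. Both statements thus follow from Theorem \ref{Thm=B} applied to the exponent $1$.
\end{proof}

\section{Examples}\label{Sec=Examples}

\subsection{Fourier multipliers on discrete groups}
For a function $\phi$ on a discrete group $\Gamma$ let $m_\phi$ be the multiplier $\lambda_g\mapsto\phi(g)\lambda_g$. Let $M_0A(\Gamma)$ be the space of those $\phi$ for which $m_\phi$ extends to a normal completely bounded map on $L(\Gamma)$, with the completely bounded norm. It is the dual of the closure $Q(\Gamma)$ of $\ell^1(\Gamma)$ in $M_0A(\Gamma)^*$. The group has the approximation property of \cite{HK} if the constant function $1$ lies in the weak$^*$ closure of the finitely supported functions. The first half of the following argument is as in \cite{JR}.

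\begin{proof}[Proof of Corollary \ref{Cor=C}]
The adjoint of $m_\phi$ is the multiplier of $g\mapsto\phi(g^{-1})$, so we may assume that $p\geq2$. For $\phi\in M_0A(\Gamma)$ the norm of $m_\phi$ on $L^2(L(\Gamma))$ is $\|\phi\|_\infty\leq\|\phi\|_{M_0A(\Gamma)}$. By interpolation $\phi\mapsto m_\phi$ is a contraction $M_0A(\Gamma)\to\cB_p$ in the operator space setting. The functional $\phi\mapsto\langle m_\phi,u\rangle$ belongs to $Q(\Gamma)$ for $u\in\mathbb C[\Gamma]\odot\mathbb C[\Gamma]$, and hence by density for all $u\in\cN_p$. So $\id$ lies in the weak$^*$ closure of
\[
V=\{m_\phi\mid\phi\text{ finitely supported}\}\subseteq\cF_p.
\]
Corollary \ref{Cor=Contractive} provides complete contractions $m_{\phi_i}\in V$ converging pointwise to the identity. Evaluating at $\lambda_g$ gives $\phi_i(g)\to1$.
\end{proof}

Hyperbolic groups are weakly amenable \cite{Oza}, so the corollary applies to all of them, with no assumption of residual finiteness or hyperlinearity.

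\begin{rem}
The exponent $q=1$ cannot be allowed in Theorem \ref{Thm=B}. The group $\Gamma=\Z^2\rtimes SL_2(\Z)$ has the approximation property but is not weakly amenable (see \cite{HK}), so $L^1(L(\Gamma))$ has the OAP and fails the CBAP.
\end{rem}

\subsection{The critical exponent of a von Neumann algebra}
Define
\[
p_c(M)=\sup\{p\in[2,\infty)\mid L^p(M)\text{ has the OAP}\}\in[2,\infty].
\]
By Theorem \ref{Thm=B} this single number governs all three operator space approximation properties, except possibly at the critical value itself. For $1<p<\infty$ the space $L^p(M)$ has the CCAP if $\max(p,p')<p_c(M)$, and it fails the OAP if $\max(p,p')>p_c(M)$. By Theorem \ref{Thm=Core} a $\sigma$-finite von Neumann algebra and its core have the same critical exponent. Theorem \ref{Thm=A} shows that $p_c(M)=\infty$ if $M$ has the w$^*$OAP; we do not know whether the converse holds.

On the other hand, \cite{LdlS} and \cite[Theorem 1.1]{dLdlS} give
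\[
p_c\big(L(SL_{2n+1}(\Z))\big)\leq2+\frac2n,\qquad n\geq1.
\]
By Lemma \ref{Lem=Corners}(1) the direct sum of these algebras has critical exponent $2$. In particular Theorem \ref{Thm=A} fails for every $p\neq2$ if the hypothesis on $M$ is dropped.

\begin{thebibliography}{99}

\bibitem{Cal} B. Calvert, \emph{Convergence sets in reflexive Banach spaces}, Proc. Amer. Math. Soc. 47 (1975).

\bibitem{CKSVW} M. Caspers, M. Klisse, A. Skalski, G. Vos, M. Wasilewski, \emph{Relative Haagerup property for arbitrary von Neumann algebras}, arXiv preprint (2021).

\bibitem{CS} M. Caspers, A. Skalski, \emph{The Haagerup property for arbitrary von Neumann algebras}, Int. Math. Res. Not. (2015).

\bibitem{DU} J. Diestel, J. J. Uhl, \emph{Vector measures}, Amer. Math. Soc., 1977.

\bibitem{ER} E. Effros, Z.-J. Ruan, \emph{Operator spaces}, Oxford University Press, 2000.

\bibitem{Gro} A. Grothendieck, \emph{Produits tensoriels topologiques et espaces nucl\'eaires}, Mem. Amer. Math. Soc. 16 (1955).

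\bibitem{Haa} U. Haagerup, \emph{The Grothendieck inequality for bilinear forms on $C^*$-algebras}, Adv. Math. 56 (1985).

\bibitem{HJX} U. Haagerup, M. Junge, Q. Xu, \emph{A reduction method for noncommutative $L_p$-spaces and applications}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{HK} U. Haagerup, J. Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem{HX} J. Huang, R. Xu, \emph{Approximation properties and local matrix structure in noncommutative $L_p$-spaces}, arXiv:2611.40930.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem{Jun} M. Junge, \emph{Fubini's theorem for ultraproducts of noncommutative $L_p$-spaces}, Canad. J. Math. 56 (2004).

\bibitem{JR} M. Junge, Z.-J. Ruan, \emph{Approximation properties for noncommutative $L_p$-spaces associated with discrete groups}, Duke Math. J. 117 (2003).

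\bibitem{dLdlS} T. de Laat, M. de la Salle, \emph{Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders}, J. Reine Angew. Math. 737 (2018).

\bibitem{LdlS} V. Lafforgue, M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011).

\bibitem{LT} J. Lindenstrauss, L. Tzafriri, \emph{Classical Banach spaces I}, Springer, 1977.

\bibitem{Oza} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem{Pis98} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque 247 (1998).

\bibitem{PX} G. Pisier, Q. Xu, \emph{Non-commutative $L^p$-spaces}, in: Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003.

\bibitem{Ray} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory 48 (2002).

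\bibitem{Ric} \'E. Ricard, \emph{H\"older estimates for the noncommutative Mazur maps}, Arch. Math. 104 (2015).

\bibitem{dlS} M. de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{Sza} A. Szankowski, \emph{On the uniform approximation property in Banach spaces}, Israel J. Math. 49 (1984).

\bibitem{Tak} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem{SL3} \emph{Completely contractive approximation on noncommutative $L^p$-spaces of $\mathrm{SL}_3$ lattices}, arXiv:2612.13184.

\end{thebibliography}

\end{document}
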